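\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\tn}[1]{{\interleave #1\interleave}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}

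\begin{document}

\title[Low Mach number limit and acoustic radiation force]{The low Mach number limit for a rigid body in a compressible inviscid fluid and the acoustic radiation force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the low Mach number limit of the barotropic Euler equations coupled with a free rigid body in a bounded container of $\R^3$, for large ill-prepared data. We show that classical solutions exist on a time interval independent of the Mach number, and that their limit is in general not a solution of the incompressible fluid-body system. The body feels an additional force, with potential $\sum_jI_j\sigma_j(q)$. Here the $\sigma_j(q)$ are the eigenfrequencies of the coupled acoustic problem when the body is at position $q$, and the $I_j$ are the initial wave actions. For flows with arbitrary vorticity and finitely many excited modes, we prove convergence as long as the limit solution stays smooth, avoids eigenvalue crossings and does not stick to resonances. For a generic container and generic potential data, with infinitely many excited modes, we prove convergence with no spectral assumption, until the limit trajectory hits the wall, or on every bounded time interval if it never does.
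\end{abstract}
\maketitle

\section{Introduction}

A rigid body is placed in a closed container filled with a slightly compressible perfect fluid. We ask which equations govern its motion when the Mach number tends to zero. The data are ill-prepared, so that a fixed part of the energy is carried by fast acoustic waves, which can neither escape nor be damped. We begin by describing the model.

\subsection{Statement of the problem}

The container $\Omega\subset\R^3$ is a smooth bounded connected open set. The reference body $\cS$ is the closure of a smooth bounded open set with connected boundary, and its center of mass is the origin. A position of the body is a rigid motion $q=(h,Q)\in SE(3)$, $qx=h+Qx$. We set
$$\cQ=\{q\in SE(3):\ q\cS\subset\Omega\},\qquad \cF_q=\Omega\setminus q\cS,$$
and we write $n$ for the outward unit normal of the connected set $\cF_q$.

The velocity of the body in its own frame is $\theta=(l,\omega)\in\R^6$. This means $h'=Ql$ and $Q'x=Q(\omega\times x)$, which we abbreviate as $q'=q\theta$. The associated rigid vector field is $\theta^\sharp(y)=Q(l+\omega\times q^{-1}y)$. We define $K:\partial\cF_q\to\R^6$ and $b(f)\in\R^6$ by
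$$K\cdot\theta=\theta^\sharp\cdot n\ \text{ on }q\partial\cS,\qquad K=0\ \text{ on }\partial\Omega,\qquad b(f)=\int_{\partial\cF_q}fK .$$
Thus $b(f)$ collects the force and the torque exerted by a pressure $f$, and $b(1)=0$. The body has mass $m_\cS>0$ and a positive definite inertia tensor $J_0$. We put $\cM=\diag(m_\cS I_3,J_0)$ and $\gamma(\theta)=(m_\cS\, l\times\omega,\ (J_0\omega)\times\omega)$.

The pressure law $P$ is smooth near $1$, with $P'(1)=1$. Let $\eps$ be the Mach number. We define $p$ by $P(\rho)=P(1)+\eps p$, so that $\rho=r(\eps p)$ with $r(0)=r'(0)=1$. The system is the following.
\begin{itemize}
\item Fluid equations, in $\cF_{q(t)}$:
\begin{equation}\label{fluid}
\frac{r'}{r}(\eps p)(\partial_t+u\cdot\nabla)p+\frac1\eps\dv u=0,\qquad r(\eps p)(\partial_t+u\cdot\nabla)u+\frac1\eps\nabla p=0.
\end{equation}
\item Rigid body equations:
\begin{equation}\label{body}
\cM\theta'=\gamma(\theta)+\frac1\eps b(p),\qquad q'=q\theta .
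\end{equation}
\item Boundary condition:
\begin{equation}\label{bc}
u\cdot n=K\cdot\theta\quad\text{on }\partial\cF_{q(t)}.
\end{equation}
\end{itemize}
The initial values of $(p,u,\theta)$ are of size one. In particular the acceleration of the body is of size $1/\eps$.

Without a body, this limit is classical. We refer to \cite{KM,Sch86} for well-prepared data, and to \cite{Sch94,Secchi,Cheng} for ill-prepared data in periodic or fixed bounded domains. In those settings the sound waves persist, but the mean flow solves the incompressible Euler equations and does not see them. For non-isentropic flows, uniform estimates are due to M\'etivier and Schochet \cite{MS01} and, with boundaries, to Alazard \cite{Alazard}. The acoustic spectrum then depends on the solution, and the resulting difficulties with eigenvalue crossings and resonances are analyzed in \cite{BDGL,MS03}.

With a body, the incompressible system is well understood, see for instance \cite{HST}. The compressible one was solved for fixed $\eps$ by Rousset and Su \cite{RS}, and a weak-strong uniqueness theorem was then obtained in \cite{LW}. The low Mach number results that we know concern viscous fluids. Eiter, Ne\v casov\'a and Oschmann \cite{ENO} treat exterior flows around a body with prescribed motion. Bhandari, Ne\v casov\'a and Roy \cite{BNR1,BNR2} treat the joint low Mach number and inviscid limit for a free body by the relative energy method. In \cite{BNR2} the data are well-prepared and the fluid fills an exterior domain. In both papers the limit is the usual incompressible fluid-body system. We know of no earlier uniform estimate for \eqref{fluid}--\eqref{bc}, and of no description of its limit for ill-prepared data.

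In physics, it has long been known that standing waves exert a mean force on an immersed object \cite{King,Gorkov}. This is the principle of acoustic levitation. Putterman, Rudnick and Barmatz \cite{PRB} related this force to the shift of the resonance frequency of the cavity by a formal argument of adiabatic invariance. Our results derive such a law from the nonlinear equations, for a freely moving body of any size and shape.

\subsection{Main results}

We write $X=(u,\theta)$ and $U=(p,X)$, and we use the scalar products
$$\langle X,\tilde X\rangle=\int_{\cF_q}u\cdot\tilde u+\cM\theta\cdot\tilde\theta,\qquad \langle U,\tilde U\rangle=\int_{\cF_q}p\tilde p+\langle X,\tilde X\rangle .$$
A pair $X$ is \emph{incompressible} if $\dv u=0$ and $u\cdot n=K\cdot\theta$. Let $\Pi=\Pi_q$ be the orthogonal projector on such pairs. Its kernel consists of the pairs
$$\cG f=(\nabla f,-\cM^{-1}b(f)),\qquad f\in H^1(\cF_q).$$
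The acoustic modes are the eigenfunctions in $L^2(\cF_q)$ of the form $\langle\cG f,\cG f\rangle$. They solve
\begin{equation}\label{eig}
-\Delta\varphi_j=\sigma_j^2\varphi_j\ \text{ in }\cF_q,\qquad \partial_n\varphi_j=-K\cdot\cM^{-1}b(\varphi_j)\ \text{ on }\partial\cF_q .
\end{equation}
We leave the constants aside, order the frequencies as $0<\sigma_1(q)\le\sigma_2(q)\le\cdots$, take the $\varphi_j$ real and orthonormal, and set $e_j=\cG\varphi_j/\sigma_j$. Every $U$ has the orthogonal decomposition
\begin{equation}\label{dec}
U=(\bar p,\Pi X)+\sum_{j\ge1}(\alpha_j\varphi_j,\beta_je_j),\qquad\text{and we set}\quad I_j=\frac{\alpha_j^2+\beta_j^2}{2\sigma_j}.
\end{equation}
Here $\bar p$ is the mean value of $p$. The number $I_j$ is the \emph{action} of the $j$-th mode.

For a function of $q$, we denote by $\partial_\xi$ the derivative along a curve with $q'=q\xi$, and we write $\partial_\xi\sigma=\xi\cdot\nabla_q\sigma$. The limit system, with unknowns $q$ and $Y=(V,\Theta)$ and with constants $I_j$, is
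\begin{equation}\label{limit}
\left\{\begin{aligned}
&\partial_tV+V\cdot\nabla V+\nabla\pi=0,\quad\dv V=0\ \text{ in }\cF_{q(t)},\qquad V\cdot n=K\cdot\Theta\ \text{ on }\partial\cF_{q(t)},\\
&\cM\Theta'=\gamma(\Theta)+b(\pi)-\sum_{j\ge1}I_j\nabla_q\sigma_j(q),\qquad q'=q\Theta .
\end{aligned}\right.
\end{equation}
An integer $m\ge4$ is fixed from now on. A solution of \eqref{limit} on $[0,T]$ is required to satisfy $q\in C^1([0,T];\cQ)$ and $Y\in L^\infty H^m\cap W^{1,\infty}H^{m-1}$. Function spaces on moving domains are understood through the change of variables of Section \ref{secchart}, where the compatibility conditions are also recalled.

\begin{thm}\label{thmunif}
Let $\cK\subset\cQ$ be compact and $R>0$. There are $T,\eps_0,C>0$ and a compact set $\cK'\subset\cQ$ with the following property. For $\eps\le\eps_0$ and all compatible data with $q_0\in\cK$ and $\|U_0\|_{H^m}\le R$, the system \eqref{fluid}--\eqref{bc} has a unique classical solution on $[0,T]$, and $q(t)\in\cK'$, $\|U(t)\|_{H^m}\le C$ on this interval.
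\end{thm}

We call \emph{admissible} a family of compatible data $(q_0^\eps,U_0^\eps)$, where $\eps\to0$ possibly along a sequence, such that $q_0^\eps\to q_0\in\cQ$, and $U_0^\eps$ is bounded in $H^m$ and converges in $L^2$ to some $U_0=(p_0,X_0)$ with $\bar p_0=0$. The last condition normalizes the mean density. We write $Y_0=(V_0,\Theta_0)=\Pi X_0$. We denote by $I_j$ the actions of $U_0$, and by $I_j^\eps(t)$ those of the solution $U^\eps(t)$. By Proposition \ref{data}, every element of
$$\cD^m(q_0)=\Bigl\{U_0:\ \bar p_0=0,\ \ Y_0\in H^m,\ \ \sum_j\sigma_j^{2m+1}I_j<\infty\Bigr\}$$
is the limit in $H^m$ of an admissible family.

\begin{definition}\label{regular}
Let $N\ge0$. A pair $(q,\Theta)\in\cQ\times\R^6$ is \emph{$N$-regular} if $\sigma_1,\dots,\sigma_N$ are simple at $q$ and if the following holds for every function $f=\sigma_i+\sigma_j-\sigma_k$, with $i,j\le N$ and $k\ge1$, which vanishes at $q$. The frequency $\sigma_k$ is simple at $q$, the Taylor series of $f$ at $q$ is not zero, and its first nonzero homogeneous term does not vanish in the direction $\Theta$.
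\end{definition}

In particular, resonances are allowed if they are crossed transversally.

\begin{thm}\label{thmconv}
Consider an admissible family such that $I_j=0$ for $j>N$. Let $(q,Y)$ be a solution of \eqref{limit} on $[0,T]$ with data $(q_0,Y_0)$, such that $(q(t),\Theta(t))$ is $N$-regular for all $t\in[0,T]$. Then, for small $\eps$, the solution of \eqref{fluid}--\eqref{bc} exists on $[0,T]$ and is bounded in $H^m$ independently of $\eps$. Moreover, uniformly on $[0,T]$,
\begin{equation}\label{conv}
q^\eps\to q,\qquad \Pi X^\eps\to Y\ \text{ in }H^{m-1},\qquad I_j^\eps\to I_j\ \text{ for every }j,
\end{equation}
and the part of $U^\eps$ carried by the modes $j>N$ tends to zero in $H^{m-1}$. If $(q_0,\Theta_0)$ is $N$-regular, such a solution $(q,Y)$ exists for some $T>0$.
\end{thm}

The case $N=0$ is that of well-prepared data, and involves no spectral condition.

The next result allows both vorticity and infinitely many modes. For $\xi\in\R^6$, let $\chi_\xi$ be the Kirchhoff potential, which is harmonic in $\cF_q$ with $\partial_n\chi_\xi=K\cdot\xi$. The added mass matrix is given by $\cM_a(q)\xi\cdot\xi'=\int_{\cF_q}\nabla\chi_\xi\cdot\nabla\chi_{\xi'}$.

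\begin{thm}\label{thmfail}
Consider an admissible family, and assume that all the frequencies are simple at $q_0$. Let $\Theta_{\rm inc}$ be the velocity of the body in the incompressible system, that is \eqref{limit} without the sum, with data $(q_0,Y_0)$. Then every limit point $q$ of the trajectories $q^\eps$ satisfies $q'=q\Theta$ with
$$\Theta(t)=\Theta_{\rm inc}(t)-t\,\bigl(\cM+\cM_a(q_0)\bigr)^{-1}\sum_{j\ge1}I_j\nabla_q\sigma_j(q_0)+o(t)\qquad\text{as }t\to0^+ .$$
If the sum is not zero, no subsequence converges to the incompressible motion, on any interval $[0,t]$ with $t>0$.
\end{thm}

Finally, we remove the spectral assumptions in generic situations. Given a container $\Omega_0$, let $\Omega_g$ be the domain bounded by $\{x+g(x)n(x):x\in\partial\Omega_0\}$, for $g\in C^\infty(\partial\Omega_0)$ small in the uniform norm. A property holds for a \emph{generic container} if, for every $\Omega_0$, it holds for a residual set of such $g$. We call $U_0$ \emph{potential} if $u_0$ is a gradient, or equivalently if $V_0=\nabla\chi_{\Theta_0}$. When the spectrum is simple, a potential datum in $\cD^m(q_0)$ is determined, up to the phases of its modes, by its \emph{parameters} $(q_0,\Theta_0,I)$. They range over the Baire space
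$$\mathfrak X=\cQ\times\R^6\times\Bigl\{(I_j)_{j\ge1}:\ I_j\ge0,\ \sum_jj^{(2m+1)/3}I_j<\infty\Bigr\},$$
where the last factor carries the weighted $\ell^1$ distance.

\begin{thm}\label{thmgen}
For any body and a generic container, the following statements hold.
\begin{itemize}
\item[(i)] At almost every $q_0\in\cQ$, all the frequencies are simple, no relation $\sigma_i+\sigma_j=\sigma_k$ holds, and $\nabla_q\sigma_j\neq0$ for all $j$. At such a position, Theorem \ref{thmconv} applies for a positive time to all data with finitely many modes, and the incompressible limit fails for an open and dense set of $U_0\in\cD^m(q_0)$.
\item[(ii)] There is a residual set $\mathfrak R\subset\mathfrak X$ such that, for each $(q_0,\Theta_0,I)\in\mathfrak R$, the system \eqref{limit} has a solution $(q,Y)$ on an interval $[0,T_*)$, $T_*>0$, with the properties below.
\begin{itemize}
\item All the frequencies are simple along $q$. Either $T_*=\infty$, or $\dist(q(t)\cS,\partial\Omega)\to0$ as $t\to T_*$.
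\item Let $(q_0,U_0^\eps)$ be any admissible family converging in $H^m$ to a potential datum with these parameters, and let $T<T_*$. Then the solution of \eqref{fluid}--\eqref{bc} exists on $[0,T]$ for small $\eps$, and \eqref{conv} holds for the whole family.
\end{itemize}
\end{itemize}
\end{thm}

\begin{rmk}\label{kirchhoff}
In (ii) one has $V=\nabla\chi_\Theta$. By Kirchhoff's theorem \cite[Chapter VI]{Lamb}, a pair $(q,Y)$ of this form solves \eqref{limit} exactly when $q$ solves the Lagrange equations for
\begin{equation}\label{lagr}
\frac12\bigl(\cM+\cM_a(q)\bigr)\Theta\cdot\Theta-\sum_jI_j\sigma_j(q).
\end{equation}
The phases of the waves and the nonlinear part of the pressure law leave no trace in the limit.
\end{rmk}

\begin{rmk}
We do not describe the limit beyond a crossing which involves an excited mode. In finite dimension it is known that the limit may then fail to be unique \cite{Takens}. For data having both vorticity and infinitely many modes, we obtain Theorems \ref{thmunif} and \ref{thmfail} and the conditional statement in Remark \ref{conditional}, but no analogue of Theorem \ref{thmgen}(ii).
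\end{rmk}

The starting point of the proof is the mechanism used in \cite{RS}. After a change of variables which is rigid near the body and trivial near the wall, the uncontrolled trace of the highest time derivative of the pressure cancels against the energy of the body. We choose a change of variables depending only on the current position $q$. The cancellation then says that the terms of size $1/\eps$, including the force on the body, form a skew-symmetric operator independent of $q$. This allows us to use the weighted time derivatives of \cite{MS01,Alazard}.

The second difficulty is that the velocity of the body oscillates with amplitude of order one, so the boundary cannot be treated as slowly moving. We obtain the force and the conservation of the actions from two identities for the nonlocal problem \eqref{eig}. The unexcited modes are controlled through the total energy, so that no information on their crossings is needed. The form of \eqref{lagr} is the one found for finite dimensional systems with a strong constraining force \cite{RU,Takens}, and the use of weak limits in that context is due to Bornemann \cite{Bornemann}.

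The last step is to rule out crossings and persistent resonances. We use Henry's methods for perturbations of the boundary \cite{Henry}; see \cite{Teytel,PS} for related genericity results. We combine them with Liouville's theorem for \eqref{lagr} and a Baire argument.

\subsection{Organization of the paper}
Section \ref{secchart} contains the reduction to a fixed domain, and Section \ref{secunif} the proof of Theorem \ref{thmunif}. The averaging is carried out in Section \ref{secav}, and Theorems \ref{thmconv} and \ref{thmfail} are deduced in Section \ref{secproof}. Sections \ref{secgen} and \ref{secbaire} deal with Theorem \ref{thmgen}. Product estimates and the construction of compatible data are given in the appendix.

\subsection{Notations}
We write $\|\cdot\|_s$ for the $H^s$ norm, including $|\theta|$ for the solid component, and $\|\cdot\|$ for the norm associated with $\langle\cdot,\cdot\rangle$. At a given time we set
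$$Z=\eps\partial_t,\qquad \tn{f}_s=\sum_{k\le s}\|Z^kf\|_{s-k}.$$
The symbols $\int$ and $\int_\partial$ denote integrals over the fluid domain and over its boundary. For a function of $(q,y)$, the derivative $\partial_\xi$ is taken at a fixed point $y$ of physical space. We write $\lambda_j=\sigma_j^2$. The bracket on $\R^6$ is
$$[(l,\omega),(l',\omega')]=(\omega\times l'-\omega'\times l,\ \omega\times\omega'),\qquad\text{so that}\quad\gamma(\theta)\cdot\xi=\cM\theta\cdot[\theta,\xi].$$

\section{Reduction to a fixed domain}\label{secchart}

Fix $q_*\in\cQ$ and a function $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $q_*\cS$. For $q$ in a small closed ball $\cN$ around $q_*$, the map
$$\Phi_q(x)=x+\chi(x)(qq_*^{-1}x-x)$$
is a diffeomorphism from $\cF_{q_*}$ onto $\cF_q$, and it is real analytic in $q$. We call $\cN$ a \emph{chart}. Set
\begin{equation}\label{piola}
J=\det\nabla\Phi_q,\qquad G=J^{-1}\nabla\Phi_q^\intercal\nabla\Phi_q,\qquad v=J(\nabla\Phi_q)^{-1}u\circ\Phi_q .
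\end{equation}
In a chart, $U$ stands for $(p\circ\Phi_q,v,\theta)$, and we keep the letter $p$ for its first component. The Piola identity gives $\dv v=J(\dv u)\circ\Phi_q$. Since $\Phi_q$ is rigid near the body and is the identity near the wall, $K$ and $b$ become independent of $q$, and \eqref{bc} becomes
\begin{equation}\label{bc2}
v\cdot n=K\cdot\theta\quad\text{on }\partial\cF_{q_*}.
\end{equation}
The material derivative becomes $\partial_t+w\cdot\nabla$, where $w=J^{-1}v-(\nabla\Phi_q)^{-1}\partial_\theta\Phi_q$. This field is linear in $U$, and it is tangent to the boundary by \eqref{bc2}. We multiply the two equations \eqref{fluid} by $J$ and $\nabla\Phi_q^\intercal$ respectively, and obtain
\begin{equation}\label{sys}
A(q,\eps p)(\partial_t+w\cdot\nabla)U+\frac1\eps LU=S(q,\eps p)[X,X],\qquad q'=q\theta,
\end{equation}
where
$$A=\diag\Bigl(J\frac{r'}{r},\ rG,\ \cM\Bigr),\qquad LU=(\dv v,\ \nabla p,\ -b(p)).$$
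The term $S$ is quadratic in $X$, contains no derivative, and has smooth coefficients. Its last component is $\gamma(\theta)$.

Let $(\cdot,\cdot)$ be the standard scalar product of $L^2\times(L^2)^3\times\R^6$. If $U,\tilde U\in H^1$ satisfy \eqref{bc2}, then
\begin{equation}\label{skew}
(LU,\tilde U)+(U,L\tilde U)=\int_\partial(\tilde p\,v\cdot n+p\,\tilde v\cdot n)-b(p)\cdot\tilde\theta-b(\tilde p)\cdot\theta=0 .
\end{equation}
With $A_0(q)=A(q,0)$ we have $\langle U,\tilde U\rangle=(A_0U,\tilde U)$. The acoustic operator $\cL_q=A_0^{-1}L$ is thus skew-symmetric for $\langle\cdot,\cdot\rangle$. In physical variables $\cL_qU=(\dv u,\cG p)$. The pairs $e_j$ satisfy the boundary condition, and
\begin{equation}\label{rot}
\cL_q(\varphi_j,0)=\sigma_j(0,e_j),\qquad\cL_q(0,e_j)=-\sigma_j(\varphi_j,0).
\end{equation}

The field $Gv=\nabla\Phi_q^\intercal\,u\circ\Phi_q$ is the pull-back of $u$ as a one-form, so $\curl(Gv)$ represents the vorticity. We recall the estimate
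$$\|u\|_{s+1}\le C\bigl(\|\dv u\|_s+\|\curl u\|_s+\|u\cdot n\|_{H^{s+1/2}(\partial\cF_q)}+\|u\|_0\bigr),$$
see \cite{BB}. It gives, uniformly for $q\in\cN$ and for $U$ satisfying \eqref{bc2},
\begin{equation}\label{ell}
\|U\|_{s+1}\le C\bigl(\|\cL_qU\|_s+\|\curl(Gv)\|_s+\|U\|_0\bigr).
\end{equation}

In a chart, the Rayleigh quotient of \eqref{eig} is
$$\Bigl(\int G^{-1}\nabla f\cdot\nabla f+\cM^{-1}b(f)\cdot b(f)\Bigr)\Big/\int Jf^2,\qquad f\in H^1(\cF_{q_*}).$$
Since $b(1)=0$, the numerator is comparable to $\int|\nabla f|^2$. The min-max principle and Weyl's law for the Neumann Laplacian give
\begin{equation}\label{weyl}
C^{-1}j^{1/3}\le\sigma_j(q)\le Cj^{1/3},\qquad|\sigma_j(q)-\sigma_j(\tilde q)|\le C\sigma_j(q)\dist(q,\tilde q),
\end{equation}
for $q,\tilde q\in\cN$, with $C$ independent of $j$. By perturbation theory \cite[Chapter VII]{Kato} and elliptic regularity, a simple frequency is real analytic in $q$, and its eigenfunction can be chosen locally as a smooth function of $(q,x)$. Also $\Pi_qX=X-\cG f$, where $\langle\cG f,\cG g\rangle=\langle X,\cG g\rangle$ for all $g\in H^1$. Hence $\Pi_q$ depends smoothly on $q$ as a bounded operator on each $H^s$, $s\ge0$.

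\begin{definition}
Repeated use of \eqref{sys} expresses $Z^kU$ at time zero as a function $\mathcal U_k(\eps,q_0,U_0)$ of the data. The data are \emph{compatible to order $s-1$} if $\mathcal U_k$ satisfies \eqref{bc2} for $k\le s-1$. We say \emph{compatible} when $s=m$.
\end{definition}

We use the following result, for the pressure law $\eps^{-2}P$ and a constant entropy. The change of variables in \cite{RS} agrees with ours near the boundary, and leads to the same solution class and compatibility conditions.

\begin{thm}[{\cite[Theorem 1.1]{RS}}]\label{RS}
Fix $\eps>0$ and an integer $s\ge3$. Let $q_0\in\cQ$ and $U_0\in H^s$ be compatible to order $s-1$, with $\eps p_0$ taking its values in a compact interval on which $r$ is smooth and $r,r'>0$. Then, for some $T>0$, there is a unique solution with $(p,v)\in\bigcap_{k\le s}C^k([0,T];H^{s-k})$ and $\theta\in C^s[0,T]$.
\end{thm}

\section{Uniform estimates}\label{secunif}

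\begin{prop}\label{apriori}
For every chart $\cN$ there is $C_0\ge1$, and for every $\Xi>0$ there are $\eps_\Xi,C_\Xi>0$, such that the following holds. Let $\eps\le\eps_\Xi$, and consider a solution in the class of Theorem \ref{RS} with $s=m$. If $q\in\cN$ and $\|U\|_{m-1}\le\Xi$ on $[0,t]$, then
$$1+\|U(t)\|_m\le C_0e^{C_\Xi t}\bigl(1+\|U(0)\|_m\bigr).$$
\end{prop}

\begin{proof}
Constants denoted by $C$ depend only on the chart. We take $\eps_\Xi$ so small that $\frac12A_0\le A\le2A_0$. Set $U_k=Z^kU=(p_k,v_k,\theta_k)$ and $\zeta=\curl(Gv)$, and define
$$E_m=\sum_{k\le m}(AU_k,U_k)+\|\zeta\|_{m-1}^2 .$$
For $k\le m-1$, the vector $U_k$ satisfies \eqref{bc2}.

{\bf Step 1}. {\em Equivalence of the norms.} We write \eqref{sys} as
\begin{equation}\label{fast}
ZU+\cL_qU=\eps F_0,\qquad F_0=-\eps^{-1}(A^{-1}-A_0^{-1})LU-w\cdot\nabla U+A^{-1}S .
\end{equation}
The matrix $\eps^{-1}(A^{-1}-A_0^{-1})$ is a smooth function of $(x,q,p,\eps)$, and its solid block is zero. So $F_0$ is affine in $\nabla U$, with coefficients which are smooth functions of $(x,q,U,\eps)$. Using \eqref{fast}, the relation $Zq=\eps q\theta$ and \eqref{sob}, we bound $\|U_k\|_{m-1-k}$ by induction on $k$. This gives $\tn{U}_{m-1}\le C_\Xi$.

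Applying $Z^k$ to \eqref{fast}, for $k\le m-1$, we find
\begin{equation}\label{fastk}
U_{k+1}+\cL_qU_k=\eps F_k,\qquad F_k=Z^kF_0-\eps^{-1}[Z^k,A_0^{-1}]LU .
\end{equation}
Since $\eps^{-1}ZA_0^{-1}=\partial_\theta A_0^{-1}$, Lemma \ref{prod} gives $\|F_k\|_{m-k-1}\le C_\Xi(1+\tn{U}_m)$. By increasing induction on $k$,
\begin{equation}\label{up}
\tn{U}_m\le C\|U\|_m+\eps C_\Xi(1+\tn{U}_m).
\end{equation}
The velocity component of $\cL_qU_{k-1}$ is $G^{-1}\nabla p_{k-1}$. For $1\le k\le m-1$, equation \eqref{fastk} therefore implies $\|\curl(Gv_k)\|_{m-k-1}\le C\eps\|F_{k-1}\|_{m-k}$. We now apply \eqref{ell} to $U_k$ and get, for $0\le k\le m-1$,
$$\|U_k\|_{m-k}\le C\bigl(\|U_{k+1}\|_{m-k-1}+E_m^{1/2}\bigr)+\eps C_\Xi(1+\tn{U}_m).$$
By decreasing induction on $k$,
\begin{equation}\label{down}
\tn{U}_m\le CE_m^{1/2}+\eps C_\Xi(1+\tn{U}_m).
\end{equation}
For $\eps_\Xi$ small, \eqref{up} and \eqref{down} show that $1+\|U\|_m$, $1+\tn{U}_m$ and $1+E_m^{1/2}$ are equivalent, with constants independent of $\Xi$ and $\eps$.

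{\bf Step 2}. {\em Time derivatives.} For $k\le m$ we have
\begin{equation}\label{eqk}
A(\partial_t+w\cdot\nabla)U_k+\frac1\eps LU_k=f_k,
\end{equation}
where
$$f_k=Z^kS-\sum_{j=1}^k\binom kj\Bigl(Z^{j-1}(\partial_tA)\,Z^{k-j}(ZU)+Z^{j-1}\bigl(Z(Aw)\bigr)\cdot Z^{k-j}\nabla U\Bigr).$$
The matrix $A$ depends on $p$ only through $\eps p$, so that $\partial_tA=\partial_\theta A+(\partial_{\eps p}A)Zp$. Hence $f_k$ contains no negative power of $\eps$. Each product in the sum carries at most $m-1$ derivatives, applied to two factors which are themselves of first order in $U$. Lemma \ref{prod} with $s=m-2$, and with $s=m-1$ for $Z^kS$, gives
$$\|f_k\|_0\le C_\Xi(1+\tn{U}_m),\qquad\|\partial_tA\|_{L^\infty}+\|\nabla(Aw)\|_{L^\infty}\le C_\Xi .$$
We take the scalar product of \eqref{eqk} with $U_k$. The singular term vanishes by \eqref{skew}, and there is no other boundary term because $w\cdot n=0$. Thus
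\begin{equation}\label{en}
\frac{d}{dt}(AU_k,U_k)\le C_\Xi(1+E_m).
\end{equation}
This computation is legitimate for $k\le m-1$. For $k=m$, we perform it on the quotients $\eps\delta^{-1}(U_{m-1}(t+\delta)-U_{m-1}(t))$, which belong to $C^0H^1\cap C^1L^2$ and satisfy \eqref{bc2}. The coefficients $A$ and $Aw$ are $C^1$, and $f_{m-1}\in C^1L^2$. So the quotients solve \eqref{eqk} with a right-hand side which tends to $f_m$ in $C^0L^2$ as $\delta\to0$. This gives \eqref{en} for $k=m$ in integrated form.

{\bf Step 3}. {\em Vorticity.} The flow is barotropic, so that
$$\partial_t\zeta+w\cdot\nabla\zeta=\zeta\cdot\nabla w-\zeta\dv w .$$
The usual estimate for transport by a tangent field gives, in integrated form,
$$\frac{d}{dt}\|\zeta\|_{m-1}^2\le C\bigl(\|w\|_{W^{1,\infty}}\|\zeta\|_{m-1}+\|\zeta\|_{L^\infty}\|w\|_m\bigr)\|\zeta\|_{m-1}\le C_\Xi(1+E_m).$$
We add this to \eqref{en}, apply Gr\"onwall's lemma, and use Step 1.
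\end{proof}

\begin{proof}[Proof of Theorem \ref{thmunif}]
By a finite covering we may assume that $\cK$ lies in the interior of a chart $\cN$, in which we compute the norms. Take $\Xi=3C_0(1+R)$. Choose $T$ so that $e^{C_\Xi T}\le2$, and so that a curve starting in $\cK$ with $|\theta|\le\Xi$ cannot reach $\partial\cN$ by time $T$. By Proposition \ref{apriori} and continuity, the maximal solution satisfies $q\in\cN$ and $\|U\|_m\le2C_0(1+R)$ up to the time $\min(T,T_{\max})$.

Suppose that $T_{\max}\le T$. As $t\to T_{\max}$, $q(t)$ converges, and $U(t)$ converges strongly in $H^{m-1}$ and weakly in $H^m$. For $k\le m-1$, $Z^kU(t)$ converges weakly in $H^{m-k}$ to the value of $\mathcal U_k$ at the limit. The limit is therefore a compatible datum. We apply Theorem \ref{RS} from $T_{\max}$, forward and, by reversibility, backward in time. By uniqueness for $s=m-1$, the new solution extends the old one. This is a contradiction.
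\end{proof}

\section{Averaging of the acoustic waves}\label{secav}

\subsection{Identities for a simple mode}

We work here in physical variables. Let $\Psi_q=(\psi_q,\xi_q)$ be a pair of class $C^1$ in $(q,y)$. We associate with it the quadratic form
$$B_\Psi(X)=\int u\cdot(\partial_\theta\psi+u\cdot\nabla\psi)+\cM\theta\cdot(\partial_\theta\xi+[\theta,\xi]).$$
It contains no derivative of $X$. We write $B_\Psi(X,\tilde X)$ for its symmetric bilinear form.

\begin{lem}\label{ident}
Let $\lambda=\sigma^2$ be a simple eigenvalue of \eqref{eig}, with normalized eigenfunction $\varphi$.
\begin{itemize}
\item[(a)] If $\Psi_q=(\psi,\xi)$ is incompressible for every $q$, then $B_\Psi(\cG\varphi)=-\frac12\partial_\xi\lambda$.
\item[(b)] If $Y=(V,\Theta)$ is incompressible, then $2B_{\cG\varphi}(\cG\varphi,Y)=\partial_\Theta\lambda-\lambda\int\varphi\,\partial_\Theta\varphi$.
\end{itemize}
\end{lem}

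\begin{proof}
Write $\cG\varphi=(\nabla\varphi,\eta)$, so that $\cM\eta=-b(\varphi)$ and $\partial_n\varphi=K\cdot\eta$. We extend $\varphi$ smoothly inside the body and set
$$D(\theta,\xi)=\int_\partial(\theta^\sharp\cdot\nabla\varphi)\,K\cdot\xi .$$
This is the derivative of $b(\varphi)\cdot\xi$ in the direction $\theta$ when the function $\varphi$ and the vector $\xi$ are frozen. For any function $f$ of $(q,y)$ we have $\partial_\theta\int f=\int\partial_\theta f+\int_\partial fK\cdot\theta$. The Rayleigh quotient is stationary at $\varphi$, so we may differentiate it with $\varphi$ frozen. This gives the Hadamard formula
\begin{equation}\label{had}
\partial_\xi\lambda=\int_\partial(|\nabla\varphi|^2-\lambda\varphi^2)K\cdot\xi-2D(\xi,\eta).
\end{equation}
Rigid fields are divergence free and satisfy $\xi^\sharp\cdot\nabla\eta^\sharp-\eta^\sharp\cdot\nabla\xi^\sharp=-[\xi,\eta]^\sharp$. Since $n$ points into the body, the divergence theorem in $q\cS$ yields
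\begin{equation}\label{comm}
D(\eta,\xi)-D(\xi,\eta)=\int_{q\cS}[\xi,\eta]^\sharp\cdot\nabla\varphi=-b(\varphi)\cdot[\xi,\eta]=\cM\eta\cdot[\xi,\eta].
\end{equation}

(a) With $\varphi$ frozen, we have $\int\nabla\varphi\cdot\psi-b(\varphi)\cdot\xi=0$ for every $q$. The derivative of this identity in the direction $\eta$ is
$$\int\nabla\varphi\cdot\partial_\eta\psi+\cM\eta\cdot\partial_\eta\xi=D(\eta,\xi)-\int_\partial(\nabla\varphi\cdot\psi)K\cdot\eta .$$
Next, $\dv(\nabla\varphi\otimes\nabla\varphi)=\frac12\nabla(|\nabla\varphi|^2-\lambda\varphi^2)$, so that
$$\int\nabla\varphi\cdot(\nabla\varphi\cdot\nabla\psi)=\int_\partial(\nabla\varphi\cdot\psi)K\cdot\eta-\frac12\int_\partial(|\nabla\varphi|^2-\lambda\varphi^2)K\cdot\xi .$$
We add these two identities and the term $\cM\eta\cdot[\eta,\xi]$. By \eqref{comm},
$$B_\Psi(\cG\varphi)=D(\xi,\eta)-\frac12\int_\partial(|\nabla\varphi|^2-\lambda\varphi^2)K\cdot\xi,$$
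and (a) follows from \eqref{had}.

(b) By definition, $2B_{\cG\varphi}(\cG\varphi,Y)=T_1+T_2+T_3$, where
\begin{align*}
T_1&=\int\nabla\varphi\cdot(\partial_\Theta+V\cdot\nabla)\nabla\varphi+\cM\eta\cdot\partial_\Theta\eta,\qquad T_2=\frac12\int V\cdot\nabla|\nabla\varphi|^2,\\
T_3&=\int V\cdot\nabla\partial_\eta\varphi+\cM\Theta\cdot\partial_\eta\eta+\cM\eta\cdot[\Theta,\eta].
\end{align*}
We use that $Y$ is incompressible. First, $T_1=\frac12\partial_\Theta\|\cG\varphi\|^2=\frac12\partial_\Theta\lambda$ and $T_2=\frac12\int_\partial|\nabla\varphi|^2K\cdot\Theta$. In $T_3$, the first term is $b(\partial_\eta\varphi)\cdot\Theta$ and the second is $-b(\partial_\eta\varphi)\cdot\Theta-D(\eta,\Theta)$. Hence $T_3=-D(\Theta,\eta)$ by \eqref{comm}. By \eqref{had}, the sum is $\partial_\Theta\lambda+\frac\lambda2\int_\partial\varphi^2K\cdot\Theta$. Finally, the derivative of $\int\varphi^2=1$ gives $\int_\partial\varphi^2K\cdot\Theta=-2\int\varphi\,\partial_\Theta\varphi$.
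\end{proof}

\subsection{Balance laws}

In the rest of this section we consider solutions on $[0,T]$ issued from an admissible family, such that
\begin{equation}\label{bounded}
U^\eps\text{ is bounded in }L^\infty H^m,\qquad q^\eps\text{ stays in a compact subset of }\cQ .
\end{equation}
We often omit the index $\eps$. The mass of the fluid is conserved. So is the energy
$$\int\Bigl(\frac12\rho|u|^2+\frac{\rho}{\eps^2}\int_1^\rho\frac{P(s)-P(1)}{s^2}\,ds\Bigr)+\frac12\cM\theta\cdot\theta=\frac12\|U\|^2+O(\eps).$$
Since the volume of $\cF_q$ is constant, we obtain, uniformly in time,
\begin{equation}\label{cons}
\bar p^\eps\to0,\qquad\|U^\eps\|^2\to\|U_0\|^2 .
\end{equation}
For a pair $\Psi_q$ as above, the transport formula $\frac d{dt}\int\rho f=\int\rho(\partial_t+u\cdot\nabla)f$ and the equations \eqref{fluid}, \eqref{body} give
\begin{equation}\label{mom}
\frac d{dt}\Bigl(\int\rho u\cdot\psi+\cM\theta\cdot\xi\Bigr)=-\frac1\eps\langle\cG p,\Psi\rangle+B_\Psi(X)+O(\eps).
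\end{equation}

\begin{lem}\label{action}
Assume that $q^\eps$ stays in a compact set on which $\sigma_j$ is simple. We drop the index $j$ and set $\kappa=P''(1)/2$. There is a function $\tilde I^\eps=I^\eps+O(\eps)$ such that
\begin{equation}\label{dI}
\frac{d\tilde I^\eps}{dt}=\frac\alpha\sigma\int p\,\partial_\theta\varphi+\frac\beta{\sigma^2}\Bigl(B_{\cG\varphi}(X)-\kappa\lambda\int p^2\varphi\Bigr)-\frac{\partial_\theta\sigma}{2\sigma^2}(\alpha^2+3\beta^2)+O(\eps).
\end{equation}
\end{lem}

\begin{proof}
Let $\varrho=(\rho-1)/\eps$, so that $p=\varrho+\eps\kappa p^2+O(\eps^2)$. With $\cG\varphi=(\nabla\varphi,\eta)$, set
$$a=\int\varrho\varphi=\alpha+O(\eps),\qquad c=\int\rho u\cdot\nabla\varphi+\cM\theta\cdot\eta=\sigma\beta+O(\eps).$$
We have $\int\varphi=0$ for all $q$. Hence $a=\eps^{-1}\int\rho\varphi$ and $\int\partial_\theta\varphi=-b(\varphi)\cdot\theta=\cM\theta\cdot\eta$. The transport formula, and \eqref{mom} with $\Psi=\cG\varphi$, give
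$$a'=\frac c\eps+\int\varrho\,\partial_\theta\varphi,\qquad c'=-\frac{\lambda a}\eps-\kappa\lambda\int p^2\varphi+B_{\cG\varphi}(X)+O(\eps).$$
Here we used $\langle\cG p,\cG\varphi\rangle=\lambda\int p\varphi$. Take $\tilde I^\eps=\frac12(a^2/\sigma+c^2/\sigma^3)$. The singular terms cancel in its derivative, which is \eqref{dI}.
\end{proof}

\subsection{The averaged equations}

We apply $\Pi_q$ to the velocity part of \eqref{fast}. Since $\Pi\cG p=0$, the time derivative of $\Pi X^\eps$ is bounded in $H^{m-1}$. By Ascoli's theorem, along a subsequence,
\begin{equation}\label{slow}
q^\eps\to q\ \text{ uniformly},\qquad\Pi X^\eps\to Y=(V,\Theta)\ \text{ in }C^0H^{m-1},
\end{equation}
where $Y\in L^\infty H^m\cap W^{1,\infty}H^{m-1}$ is incompressible and $Y(0)=Y_0$. By \eqref{fast}, any weak-$*$ limit of $U^\eps$ takes its values in the kernel of $\cL_q$. So $X^\eps\rightharpoonup Y$, which implies $q'=q\Theta$ and $q\in C^1$.

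For an incompressible pair $\Psi=(\psi,\xi)$ on $\cF_{q(t)}$ we define the residual
$$\Res_t(\Psi)=\int(\partial_tV+V\cdot\nabla V)\cdot\psi+(\cM\Theta'-\gamma(\Theta))\cdot\xi .$$
For a family $\Psi_q$ of such pairs, the transport formula gives, for almost every $t$,
\begin{equation}\label{res}
\frac d{dt}\langle Y,\Psi_q\rangle=B_\Psi(Y)+\Res_t(\Psi_q),\qquad\frac d{dt}\frac12\|Y\|^2=\Res_t(Y).
\end{equation}
Given $N$, we denote by $U^\flat=\Pi^\flat_qU$ the sum of the terms $j>N$ in \eqref{dec}.

\begin{prop}\label{av}
Assume \eqref{bounded} and \eqref{slow}, and assume that $\sigma_1,\dots,\sigma_N$ are simple along $q$ on $[0,T]$. Along a further subsequence, the functions $I_j^\eps$, $j\le N$, and $\frac12\|U^{\eps,\flat}\|^2$ converge uniformly to Lipschitz functions $\bar I_j$ and $\cE_N$. For almost every $t$ the following holds.
\begin{itemize}
\item[(i)] For every incompressible pair $\Psi=(\psi,\xi)\in H^3$,
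$$\Bigl|\Res_t(\Psi)+\sum_{j\le N}\bar I_j(t)\,\partial_\xi\sigma_j(q(t))\Bigr|\le C\cE_N(t)\|\Psi\|_3 .$$
\item[(ii)] If $\sigma_i+\sigma_j\ne\sigma_k$ at $q(t)$ for all $i,j\le N$ and $k\ge1$, then $|\bar I_j'(t)|\le C_j\cE_N(t)$ for $j\le N$, and $|\cE_N'(t)|\le C'_N\cE_N(t)$.
\end{itemize}
The constants $C$ and $C_j$ do not depend on $N$. Moreover $\cE_N\le CN^{-2/3}$ for $N\ge1$.
\end{prop}

\begin{proof}
The right-hand side of \eqref{dI} is bounded, which gives the convergence of $I_j^\eps$. By \eqref{cons}, $\frac12\|U^{\eps,\flat}\|^2$ then converges uniformly to
\begin{equation}\label{EN}
\cE_N=\frac12\|U_0\|^2-\frac12\|Y\|^2-\sum_{j\le N}\sigma_j(q)\bar I_j .
\end{equation}
The last assertion follows from $\sigma_{N+1}\|U^\flat\|\le\|\cL_qU\|$ and \eqref{weyl}. The other assertions are local in time. So we work in one chart, on which $\varphi_1,\dots,\varphi_N$ and $\Pi_q^\flat$ depend smoothly on $q$.

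{\bf Step 1}. {\em Nonresonant products.} For $j\le N$ let $z_j=\alpha_j+\mathrm i\beta_j$. By \eqref{fast}, \eqref{skew} and \eqref{rot}, we have $Zz_j=-\mathrm i\sigma_j(q^\eps)z_j+O(\eps)$. Let $z^\eps$ be a monomial in the $z_j$ and their conjugates, possibly equal to $1$. Then
$$Zz^\eps=-\mathrm i\mu(q^\eps)z^\eps+O(\eps),\qquad Z(z^\eps U^\eps)=-\bigl(\cL_{q^\eps}+\mathrm i\mu(q^\eps)\bigr)(z^\eps U^\eps)+O(\eps),$$
where $\mu$ is the corresponding signed sum of frequencies. The left-hand sides tend to zero as distributions. Hence any weak-$*$ limits $z$ of $z^\eps$ and $W$ of $z^\eps U^\eps$ satisfy $\mu(q)z=0$ and $(\cL_q+\mathrm i\mu(q))W=0$ almost everywhere, and $W$ satisfies \eqref{bc2}. By skew-symmetry we obtain two rules.
\begin{itemize}
\item[(R1)] Weak limits of $z^\eps$ vanish at almost every time where $\mu(q(t))\neq0$.
\item[(R2)] Weak limits of $z^\eps U^{\eps,\flat}$ vanish at almost every time where $|\mu(q(t))|\notin\{\sigma_k(q(t)):k>N\}$.
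\end{itemize}
In particular,
\begin{equation}\label{equi}
\alpha_j^2\rightharpoonup\sigma_j\bar I_j,\qquad\beta_j^2\rightharpoonup\sigma_j\bar I_j,\qquad\alpha_j\beta_j\rightharpoonup0,
\end{equation}
and products of two amplitudes of different modes tend weakly to zero. We shall insert in \eqref{mom} and \eqref{dI} the decomposition
\begin{equation}\label{three}
U^\eps=(0,Y)+\sum_{i\le N}(\alpha_i\varphi_i,\beta_ie_i)+U^{\eps,\flat}+o(1),
\end{equation}
whose three terms we call slow, low and high. All the coefficients that appear are continuous functions of $q^\eps$, and so they converge uniformly.

{\bf Step 2}. {\em Proof of} (i). Fix an incompressible pair in $H^3(\cF_{q_*})$, and let $\Psi_q$ be the pair on $\cF_q$ which corresponds to it through \eqref{piola}. It is incompressible for every $q$, so the singular term in \eqref{mom} is zero. Moreover $|B_\Psi(X)|\le C\|\Psi\|_3\|X\|^2$.

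We expand $B_\Psi(X^\eps)$ according to \eqref{three}. The slow-low terms tend weakly to zero by (R1), and the slow-high and low-high terms do so by (R2). By \eqref{equi} and Lemma \ref{ident}(a), the low-low terms tend weakly to
$$\sum_{j\le N}\sigma_j\bar I_jB_\Psi(e_j)=-\sum_{j\le N}\bar I_j\,\partial_\xi\sigma_j .$$
Any weak limit of the high-high term is bounded by $C\cE_N\|\Psi\|_3$. The slow-slow term tends to $B_\Psi(Y)$. Comparing with \eqref{res}, we obtain the inequality in (i) for this $\Psi$ and almost every $t$. We conclude by using a countable dense set of pairs.

{\bf Step 3}. {\em Proof of} (ii). Each term on the right of \eqref{dI} is the product of $\alpha_j$ or $\beta_j$ with a quadratic form in $U$ which is bounded for $\|\cdot\|$. We expand this form according to \eqref{three}, and we take weak limits on the set of times considered in (ii).
\begin{itemize}
\item The slow-slow terms vanish by (R1) and the slow-high terms by (R2), with $\mu=\pm\sigma_j$.
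\item The low-low terms have $\mu=\pm\sigma_j\pm\sigma_i\pm\sigma_k\neq0$. They vanish by (R1).
\item The low-high terms have $|\mu|=\sigma_i+\sigma_j$ or $|\mu|=|\sigma_i-\sigma_j|<\sigma_{N+1}$. They vanish by (R2).
\item The high-high terms contribute at most $C_j\cE_N$.
\item Among the slow-low terms, only those containing the mode $j$ twice survive.
\end{itemize}
By \eqref{equi}, the limit of these last terms is
$$\bar I_j\Bigl(\int\varphi_j\partial_\Theta\varphi_j+\frac2{\lambda_j}B_{\cG\varphi_j}(\cG\varphi_j,Y)-\frac{\partial_\Theta\lambda_j}{\lambda_j}\Bigr),$$
which is zero by Lemma \ref{ident}(b). This proves the bound on $\bar I_j'$. Finally, \eqref{EN} and \eqref{res} give
$$\cE_N'=-\Bigl(\Res_t(Y)+\sum_{j\le N}\bar I_j\partial_\Theta\sigma_j\Bigr)-\sum_{j\le N}\sigma_j\bar I_j',$$
and we apply (i) with $\Psi=Y(t)$.
\end{proof}

\begin{rmk}\label{conditional}
Suppose that $\Res_t(\Psi)=-\sum_jI_j\partial_\xi\sigma_j$ for all incompressible $\Psi\in H^3$. Then $(q,Y)$ solves \eqref{limit}. Indeed, the pairs with $\xi=0$ show that $\partial_tV+V\cdot\nabla V=-\nabla\pi$ for some $\pi$, and $\int\nabla\pi\cdot\psi=b(\pi)\cdot\xi$ then gives the equation of the body.

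For arbitrary data, we may let $N\to\infty$ in Proposition \ref{av}. We find that a limit point solves \eqref{limit} whenever the spectrum stays simple along it and the times at which some relation $\sigma_i+\sigma_j=\sigma_k$ holds form a null set.
\end{rmk}

\section{Proof of Theorems \ref{thmconv} and \ref{thmfail}}\label{secproof}

\begin{proof}[Proof of Theorem \ref{thmconv}]
{\bf Step 1}. {\em Uniqueness for \eqref{limit}.} In a chart where $\sigma_1,\dots,\sigma_N$ are simple, the velocity equations in \eqref{limit} read
$$A_0(q)(\partial_t+w\cdot\nabla)Y+(\nabla\pi,-b(\pi))=S(q,0)[Y,Y]-\Bigl(0,\sum_{j\le N}I_j\nabla_q\sigma_j(q)\Bigr),$$
where we keep only the velocity blocks of $A_0$ and $S$. The constraints $\dv v=0$ and \eqref{bc2} do not depend on $q$. We subtract the equations of two solutions and take the scalar product with $Y_1-Y_2$. The pressures disappear, and $w_1$ is tangent to the boundary. The solutions are Lipschitz and the coefficients are smooth in $q$. Hence the quantity $(A_0(q_1)(Y_1-Y_2),Y_1-Y_2)+|q_1-q_2|^2$ satisfies a linear Gr\"onwall inequality. This gives uniqueness.

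{\bf Step 2}. {\em Propagation from a regular point.} Let $(\tilde q,\tilde Y,\bar I,\cE_N)$ be a limit given by Proposition \ref{av}. Assume that $\cE_N(t_1)=0$ and that $(\tilde q(t_1),\tilde\Theta(t_1))$ is $N$-regular, at a time $t_1$ before the end of its interval of definition. By \eqref{weyl}, only finitely many of the functions $f$ in Definition \ref{regular} can vanish near $\tilde q(t_1)$. If $f$ vanishes at this point, let $f_d$ be its first nonzero Taylor term, of degree $d$. Since $\tilde q$ is $C^1$,
$$f(\tilde q(t))=(t-t_1)^d\bigl(f_d(\tilde\Theta(t_1))+o(1)\bigr).$$
So there is no resonance on some interval $(t_1,t_1+\delta]$. By Proposition \ref{av}(ii) and Gr\"onwall's lemma, $\cE_N=0$ and the $\bar I_j$ are constant on this interval. By (i) and Remark \ref{conditional}, $(\tilde q,\tilde Y)$ solves \eqref{limit} there, with the actions $\bar I_j(t_1)$. Taking $t_1=0$ and using Theorem \ref{thmunif}, we obtain the last assertion of the theorem.

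{\bf Step 3}. {\em Continuation up to time $T$.} Choose compact neighborhoods $\cK\subset\operatorname{int}\cK'$ of $q([0,T])$ on which $\sigma_1,\dots,\sigma_N$ are simple. Choose $\Xi$ such that, in physical variables,
$$\Bigl\|(0,Y(t))+\sum_{j\le N}(\alpha_j\varphi_j,\beta_je_j)\Bigr\|_{m-1}\le\Xi-1$$
for all $t\le T$ and all amplitudes with $\alpha_j^2+\beta_j^2=2\sigma_j(q(t))I_j$. Let $T^\eps$ be the supremum of the times in $[0,T]$ up to which the solution exists with $q^\eps\in\cK$ and $\|U^\eps\|_{m-1}\le\Xi$. It is positive for small $\eps$, because the data converge in $H^{m-1}$.

The speed of the body is bounded on $[0,T^\eps)$. So this interval splits into a bounded number of pieces, on each of which $q^\eps$ stays in one of finitely many fixed charts. Proposition \ref{apriori} then bounds $U^\eps$ in $H^m$ on $[0,T^\eps)$. By Theorem \ref{thmunif}, the solution extends to $[0,T^\eps+2\tau]$, with $q^\eps\in\cK'$ and a uniform $H^m$ bound, for some $\tau>0$ independent of $\eps$.

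From any subsequence, extract a further one such that $T^\eps\to T_0$ and such that Proposition \ref{av} gives a limit $(\tilde q,\tilde Y,\bar I,\cE_N)$ on $[0,T_0+\tau]$. It coincides with $(q,Y,I,0)$ at $t=0$. Let $[0,t_1]\subset[0,T_0]$ be the largest interval on which they coincide. Steps 1 and 2 exclude $t_1<T_0$.

It follows that $U^{\eps,\flat}\to0$ uniformly on $[0,T^\eps]$, first in $L^2$ and then in $H^{m-1}$ by interpolation. For small $\eps$ we therefore have $\|U^\eps\|_{m-1}\le\Xi-\frac12$ and $q^\eps\in\operatorname{int}\cK$ on $[0,T^\eps]$. This forces $T^\eps=T$, and \eqref{conv} holds along the subsequence. Since the first subsequence was arbitrary, the conclusions hold for the whole family.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmfail}]
The incompressible solution exists and is unique by the case $N=0$ above and Proposition \ref{data}. By Theorem \ref{thmunif}, any limit point $q$ comes with a field $Y$ as in \eqref{slow}. The series $F=\sum_jI_j\nabla_q\sigma_j(q_0)$ converges by \eqref{weyl}.

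Fix $\xi\in\R^6$ and take $\Psi_q=(\nabla\chi_\xi,\xi)$. For every $N$, Proposition \ref{av}(i) applies on some interval $[0,t_N]$ with $t_N>0$. By continuity of $\bar I_j$ and $\cE_N$,
$$\operatorname*{ess\,lim\,sup}_{t\to0^+}\,|\Res_t(\Psi_q)+F\cdot\xi|\le C\sum_{j>N}\sigma_j(q_0)I_j .$$
The right-hand side tends to zero as $N\to\infty$, so the left-hand side is zero. Since $\int V\cdot\nabla\chi_\xi=b(\chi_\xi)\cdot\Theta=\cM_a\Theta\cdot\xi$, the first identity in \eqref{res} gives
$$(\cM+\cM_a(q(t)))\Theta(t)\cdot\xi=(\cM+\cM_a(q_0))\Theta_0\cdot\xi+t\bigl(B_\Psi(Y_0)-F\cdot\xi\bigr)+o(t).$$
The incompressible solution satisfies the same expansion with $F=0$. Its position differs from $q(t)$ by $o(t)$. Subtracting the two expansions ends the proof.
\end{proof}

\section{The spectrum in a generic container}\label{secgen}

\begin{prop}\label{generic}
For any body and a generic container, the following holds.
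\begin{itemize}
\item[(a)] The set $\mathcal C$ of positions at which some frequency is multiple is contained in a countable union of submanifolds of codimension two.
\item[(b)] No function $\sigma_i+\sigma_j-\sigma_k$ vanishes on a nonempty open subset of $\cQ$.
\item[(c)] No function $\sigma_j$ is constant on a nonempty open subset of $\cQ$.
\end{itemize}
\end{prop}

Locally in $(g,q)$, the problem \eqref{eig} in $\Omega_g$ can be pulled back to a fixed domain by a diffeomorphism which is affine in $g$. Isolated groups of eigenvalues then have spectral projectors which are smooth in $(g,q)$. Every $\nu\in C^\infty(\partial\Omega_g)$ is the normal velocity of some deformation $s\mapsto\Omega_{g+s\dot g}$. We denote derivatives at $s=0$ by a dot. For a simple eigenvalue, the argument which gave \eqref{had} gives
\begin{equation}\label{hadwall}
\dot\lambda=\int_{\partial\Omega}H(\varphi,\varphi)\,\nu,\qquad H(\varphi,\tilde\varphi)=\nabla\varphi\cdot\nabla\tilde\varphi-\lambda\varphi\tilde\varphi .
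\end{equation}
The next lemma follows an argument of Henry \cite{Henry} for the Neumann Laplacian.

\begin{lem}\label{henry}
Let $\lambda>0$, and let $\varphi,\tilde\varphi$ be smooth real solutions of $\Delta f+\lambda f=0$ in $\cF_q$ with $\partial_nf=0$ on $\partial\Omega$. If $\varphi$ vanishes on a nonempty open subset of $\partial\Omega$, then $\varphi=0$. If $H(\varphi,\tilde\varphi)=0$ on $\partial\Omega$, then $\varphi=0$ or $\tilde\varphi=0$.
\end{lem}

\begin{proof}
In the first case, the extension of $\varphi$ by zero across the open subset is a weak solution. It is therefore analytic, and it vanishes on the connected set $\cF_q$.

In the second case, suppose that $\varphi\tilde\varphi\ne0$ at some $y_0\in\partial\Omega$. We may assume $\varphi(y_0)>0$. The curve defined by $y'=\nabla\varphi(y)$, $y(0)=y_0$, stays on $\partial\Omega$. Along it we have $\varphi\ge\varphi(y_0)$ and $\frac d{dt}\tilde\varphi=\lambda\varphi\tilde\varphi$. So $\tilde\varphi$ is unbounded, which is absurd. Hence $\varphi\tilde\varphi=0$ on $\partial\Omega$, and the first case applies to one of the two functions.
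\end{proof}

\begin{proof}[Proof of Proposition \ref{generic}]
{\bf Step 1}. {\em Crossings.} Fix $j\ge1$ and $d\ge2$. Let $\Sigma$ be the set of $(g,q)$ at which $\lambda_j=\dots=\lambda_{j+d-1}$ has multiplicity exactly $d$. Near a point of $\Sigma$, choose a smooth orthonormal basis $\phi_1,\dots,\phi_d$ of the spectral subspace of this group, and set $M_{ac}=\langle\cG\phi_a,\cG\phi_c\rangle$. Then $\Sigma$ is locally contained in the zero set of
$$F=(M_{11}-M_{22},\,2M_{12}).$$
At the given point, $M$ is a scalar matrix, and as in \eqref{hadwall} we have $\dot M_{ac}=\int_{\partial\Omega}H(\phi_a,\phi_c)\nu$.

We claim that $\nu\mapsto\dot F$ is onto $\R^2$. Otherwise,
$$c_1\bigl(H(\phi_1,\phi_1)-H(\phi_2,\phi_2)\bigr)+2c_2H(\phi_1,\phi_2)=0\quad\text{on }\partial\Omega$$
for some $(c_1,c_2)\neq0$. The form $c_1(x^2-y^2)+2c_2xy$ is a product of two nonzero real linear forms. So $H(\varphi,\tilde\varphi)=0$ for two nonzero eigenfunctions, which contradicts Lemma \ref{henry}.

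Thus there are directions $g_1,g_2$, an open set $\mathcal W$ and a closed ball $\cN$, with $\mathcal W\times\cN$ a neighborhood of our point, such that the derivative of $F$ along $(g_1,g_2)$ is invertible on $\mathcal W\times\cN$. Consider the set of $g\in\mathcal W$ such that $F(g,\cdot)$ is a submersion at each of its zeros in $\cN$. It is open, because $\cN$ is compact. It is dense, by the parametric form of Sard's theorem applied to $(s,q)\mapsto F(g+s_1g_1+s_2g_2,q)$. The parameter space is second countable, so countably many such neighborhoods cover $\Sigma$. Taking all $j$ and $d$, we obtain (a).

{\bf Step 2}. {\em Resonances.} Fix $q$ and $(i,j,k)$, where $i=j$ is allowed. We show that $\sigma_i+\sigma_j=\sigma_k$ cannot hold on a nonempty open set of $g$ on which these frequencies are simple. The set of $g$ for which they are simple and resonant at $q$ is then nowhere dense. Letting $q$ run through a countable dense set and using (a), we obtain (b).

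Suppose the contrary. Sums over $a$ will have three terms, $a=i,j,k$, with signs $s_a=+,+,-$. By \eqref{hadwall}, for every $g$ in the open set,
\begin{equation}\label{first}
\sum_a\frac{s_a}{\sigma_a}\bigl(|\nabla\varphi_a|^2-\lambda_a\varphi_a^2\bigr)=0\quad\text{on }\Gamma=\partial\Omega_g .
\end{equation}
We differentiate once more and look at rapidly oscillating deformations, in the spirit of \cite{Henry}. The derivative $\dot\varphi_a$, taken at a fixed point of space, satisfies
$$(\Delta+\lambda_a)\dot\varphi_a=-\dot\lambda_a\varphi_a,\qquad\partial_n\dot\varphi_a=\dv_\Gamma(\nu\nabla\varphi_a)+\lambda_a\varphi_a\nu\ \text{ on }\Gamma,\qquad\int\varphi_a\dot\varphi_a=-\frac12\int_\Gamma\varphi_a^2\nu,$$
and the homogeneous condition of \eqref{eig} on the body. By the standard parametrix for the Neumann problem,
\begin{equation}\label{ntd}
\dot\varphi_a|_\Gamma=\Lambda_a\bigl(\dv_\Gamma(\nu\nabla\varphi_a)+\lambda_a\varphi_a\nu\bigr)+R_a\nu .
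\end{equation}
Here $R_a$ is smoothing, and $\Lambda_a$ is a pseudodifferential operator on $\Gamma$ with principal symbol $|\tau|^{-1}$, $\tau\in T^*\Gamma$. Since $\nabla\varphi_a$ is tangent to $\Gamma$, the derivative of the left-hand side of \eqref{first} is a pseudodifferential operator of order one applied to $\nu$. Its principal symbol is
$$-\frac2{|\tau|}\sum_a\frac{s_a}{\sigma_a}(\tau\cdot\nabla\varphi_a)^2 .$$
This symbol must vanish. We sum over an orthonormal basis of covectors and use \eqref{first} again. For $x_a=\sigma_a^{1/2}\varphi_a|_\Gamma$ we obtain
$$\frac{|\nabla x_k|^2}{\sigma_k^2}=\frac{|\nabla x_i|^2}{\sigma_i^2}+\frac{|\nabla x_j|^2}{\sigma_j^2},\qquad x_k^2=x_i^2+x_j^2 .$$
Where $x_k\neq0$, the second identity and the Cauchy--Schwarz inequality give $|\nabla x_k|^2\le|\nabla x_i|^2+|\nabla x_j|^2$. Since $\sigma_k>\max(\sigma_i,\sigma_j)$, the first identity forces $\nabla x_i=0$ there. The set $\{x_k\ne0\}$ is dense by Lemma \ref{henry}. So $\varphi_i$ is locally constant on $\Gamma$, and it does not vanish there, by the same lemma.

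This is true for all nearby $g$, and $\partial_n\varphi_i=0$ on $\Gamma$. Hence $\dot\varphi_i|_\Gamma$ is locally constant for every $\nu$, and the operator $\nu\mapsto\dot\varphi_i|_\Gamma$ has finite rank. But by \eqref{ntd} it is elliptic of order $-1$, with symbol $\lambda_i\varphi_i|\tau|^{-1}$. This is a contradiction.

{\bf Step 3}. {\em Dependence on the position.} Fix $j$ and a small closed ball $\cN$ of positions. As in Step 2, with a countable family of balls, it suffices to exclude that $\lambda=\lambda_j$ is simple and independent of $q\in\cN$ for all $g$ in a nonempty open set.

Suppose that it is, fix such a $g$, and let $\varphi_q$ be the eigenfunction. By \eqref{hadwall}, $H(\varphi_q,\varphi_q)|_{\partial\Omega}$ is independent of $q$. So $H(\varphi_q,\partial_\xi\varphi_q)=0$ on $\partial\Omega$. Since $\partial_\xi\lambda=0$, Lemma \ref{henry} applies and gives $\partial_\xi\varphi_q=0$ in $\cF_q$, for all $\xi$ and $q$.

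Choose the axes so that the center of $\cN$ is the identity, and take $x_0\in\partial\cS$. After a small translation of the body in the direction $n(x_0)$, a ball around $x_0$ lies in the fluid. Let $\varphi$ be the restriction to this ball of the eigenfunction for the translated position. It is analytic and not zero. If the ball is small and $q$ is close to the identity, a point of the ball which lies in $\cF_q$ stays in the fluid during the same translation of $q\cS$. Hence $\varphi_q=\varphi$ at such points. By \eqref{eig}, for every $q$ close to the identity, the germ of $\partial_n(\varphi\circ q)|_{\partial\cS}$ at $x_0$ belongs to the span of the six components of $K$.

The space of $3$-jets of functions on $\partial\cS$ at $x_0$ has dimension ten. So there is a nonzero real linear form $\ell$ on it which annihilates the components of $K$. Write $\ell(\partial_nf)=(\mathsf P(\nabla)f)(x_0)$, with $\mathsf P$ a real polynomial. In orthonormal coordinates whose third axis is $n(x_0)$, the leading part of $\mathsf P(\tau)$ is $\tau_3$ times a nonzero polynomial in $(\tau_1,\tau_2)$. It is not divisible by $|\tau|^2$. Therefore $\mathsf P(\mathrm i\tau)$ does not vanish identically on the real sphere $|\tau|^2=\lambda$.

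We have shown that $(\mathsf P(Q^\intercal\nabla)\varphi)(qx_0)=0$ for all $q=(h,Q)$ near the identity. Varying $h$, and using analyticity in $Q$, we get $\mathsf P(Q^\intercal\nabla)\varphi=0$ near $x_0$ for all $Q\in SO(3)$. The average over $SO(3)$ of $\mathsf P(-Q^\intercal\nabla)\mathsf P(Q^\intercal\nabla)$ is a polynomial in $\Delta$, and it annihilates $\varphi$. Since $\Delta\varphi=-\lambda\varphi$, it acts on $\varphi$ as multiplication by the mean value of $|\mathsf P(\mathrm i\tau)|^2$ on the sphere $|\tau|^2=\lambda$. This number is positive. So $\varphi=0$, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thmgen}}\label{secbaire}

We fix a container with the properties of Proposition \ref{generic}.

{\bf Step 1}. {\em Proof of} (i). The set $\mathcal C$ is null. The functions $\sigma_i+\sigma_j-\sigma_k$ and $\nabla_q\sigma_j$ are analytic where the frequencies involved are simple, and they do not vanish on any open set. So their zero sets are null as well. Let $q_0$ lie outside all these sets. Then every pair $(q_0,\Theta_0)$ is $N$-regular for every $N$. The map $U_0\mapsto\sum_jI_j\nabla_q\sigma_j(q_0)$ is a continuous nonzero quadratic map on $\cD^m(q_0)$. It is therefore nonzero on an open dense set, and Theorem \ref{thmfail} applies there.

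{\bf Step 2}. {\em The singular set in phase space.} Fix $N$. Let $\mathcal B\subset\cQ\times\R^6$ be the set of pairs $(q,\Theta)$ such that $q\in\mathcal C$ or $(q,\Theta)$ is not $N$-regular. We claim that $\mathcal B$ is contained in a countable union of submanifolds of codimension two.

This is known for $\mathcal C\times\R^6$. At any other point of $\mathcal B$, some analytic function $f=\sigma_i+\sigma_j-\sigma_k$ vanishes at $q$ to a finite order $d\ge1$, and $f_d(q,\Theta)=0$. Here $f_d(q,\cdot)$ is the Taylor term of degree $d$ at $q$, computed in one of countably many fixed coordinate systems. Some derivative of $f$ of order $d-1$ vanishes at $q$ and has nonzero gradient. The polynomial $f_d(q,\cdot)$ is not zero, so one of its $\Theta$-derivatives, possibly of order zero, vanishes at $\Theta$ and has nonzero $\Theta$-gradient. These two equations have independent differentials. There are countably many such pairs of equations, and the claim follows. In particular, $\mathcal B$ has zero $11$-dimensional Hausdorff measure.

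{\bf Step 3}. {\em Almost every trajectory avoids $\mathcal B$.} Fix actions with $I_j=0$ for $j>N$. Where $\sigma_1,\dots,\sigma_N$ are simple, the Lagrangian \eqref{lagr} defines a smooth local flow. It preserves the energy, which bounds $\Theta$ because the potential is nonnegative. It also preserves the Liouville measure, which has a smooth positive density on all of $\cQ\times\R^6$. By \eqref{weyl}, the vector field is bounded, say by $v_0$, on any given compact subset $\cK$ of $\cQ\times\R^6$.

We use a classical covering argument, see \cite{Aizenman}. Let $T>1$. Consider the initial points whose trajectory stays in $\cK$ on some interval $[0,t_1)$, with $1/T\le t_1\le T$, and tends to a point of $\mathcal B$ as $t\to t_1$. Cover $\mathcal B\cap\cK$ by small balls of radii $r_i<v_0/T$ with $\sum_ir_i^{11}\le\delta$. For some $i$, such a trajectory spends a time at least $r_i/v_0$ in the concentric ball of radius $2r_i$. By invariance of the measure and Fubini's theorem, the initial points with this last property have measure at most $CTv_0r_i^{11}$. We sum over $i$ and let $\delta\to0$. The set under consideration is therefore null.

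We now exhaust all $\cK$ and $T$. For almost every $(q_0,\Theta_0)$, the trajectory never meets $\mathcal B$, and it either exists for all positive times or tends to the wall. By Remark \ref{kirchhoff}, it gives a solution of \eqref{limit}. Let $\mathfrak D\subset\mathfrak X$ be the set of all parameters obtained in this way, as $N$ and $I$ vary. It is dense. For $d\in\mathfrak D$ we denote the solution by $(q_d,Y_d)$ and its actions by $I^d$.

{\bf Step 4}. {\em Stability.} For $d\in\mathfrak D$ and $k\ge1$, let $T_k(d)$ be the minimum of $k$ and of the first time at which $\dist(q_d\cS,\partial\Omega)\le1/k$. Choose $\delta\in(0,1/k]$ such that the closed $\delta$-neighborhood of $q_d([0,T_k(d)])$ lies in $\cQ$ and $\sigma_1,\dots,\sigma_k$ are simple on it.

We claim that $d$ has an open neighborhood $O_k(d)$ in $\mathfrak X$, of diameter at most $1/k$, with the following property. Take any family as in (ii) with parameters in $O_k(d)$ and $q_0\notin\mathcal C$. Then, for small $\eps$, the solution exists on $[0,T_k(d)]$, is bounded in $H^m$ independently of $\eps$, and satisfies on this interval
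\begin{equation}\label{close}
\dist(q^\eps,q_d)+\|\Pi X^\eps-Y_d\|_0+\sum_{j\le k}|I_j^\eps-I_j^d|\le\delta .
\end{equation}
In \eqref{close} the velocity fields are extended by zero to $\Omega$.

If the claim fails, there are families violating it whose parameters tend to $d$. Index them by $i$, and let $U_{0,i}$ be their limit data. By \eqref{norm} and \eqref{weyl}, the $U_{0,i}$ are bounded in $H^m$. In the $i$-th family, choose $\eps_i\le1/i$ such that the datum is within $1/i$ of $U_{0,i}$ in $H^m$, and such that either the solution does not exist on $[0,T_k(d)]$ with $H^m$ norm at most $i$, or \eqref{close} fails. Along a subsequence, the chosen data form an admissible family. Since the spectrum is simple at $q_d(0)$, its limit is a potential datum with parameters $d$. Theorem \ref{thmconv} applies to it, and this contradicts the choice of $\eps_i$.

{\bf Step 5}. {\em Conclusion.} The set $\mathcal C$ is a countable union of closed null sets, so it is meager. Hence
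$$\mathfrak R=\{q_0\notin\mathcal C\}\cap\bigcap_{k\ge1}\ \bigcup_{d\in\mathfrak D}O_k(d)$$
is residual. Take a point of $\mathfrak R$, and choose $d_k$ such that it belongs to $O_k(d_k)$. The $d_k$ converge to this point. Their energies are bounded, so the curves $q_{d_k}$ are uniformly Lipschitz. Along a subsequence, $T_k(d_k)\to T_*\in(0,\infty]$.

Let $T<T_*$, and take any family as in (ii). There is at least one, by Proposition \ref{data}. For every large $k$, \eqref{close} holds on $[0,T]$ with $d=d_k$ when $\eps$ is small. So $(q_{d_k},Y_{d_k})$ is a Cauchy sequence, and $(q^\eps,\Pi X^\eps)$ converges to its limit $(q,Y)$, which does not depend on the family. The $H^m$ bound upgrades this convergence to $H^{m-1}$. Also $I_j^\eps\to I_j$ for each $j$. By the choice of $\delta$, the curve $q$ stays in $\cQ$ and all the frequencies are simple along it.

We may therefore apply Proposition \ref{av}(i) for every $N$, with $\bar I_j=I_j$. Letting $N\to\infty$ and using Remark \ref{conditional}, we see that $(q,Y)$ solves \eqref{limit}. Finally, if $T_*<\infty$, then for large $k$ the body $q_{d_k}\cS$ is at distance $1/k$ from the wall at time $T_k(d_k)$. The uniform Lipschitz bound gives $\dist(q(t)\cS,\partial\Omega)\le C(T_*-t)$. This completes the proof.\qed

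\appendix
\section{Product estimates and compatible data}

For nonnegative integers $s_1,s_2\ge s_0$ with $s_1+s_2\ge s_0+2$, we have the classical inequality
\begin{equation}\label{sob}
\|fg\|_{s_0}\le C\|f\|_{s_1}\|g\|_{s_2}.
\end{equation}
The following lemma is the version at a fixed time, in the variable $t/\eps$, of estimates in \cite[Appendix A]{RS}.

\begin{lem}\label{prod}
Let $s\ge2$. With constants independent of $\eps$,
$$\tn{fg}_s\le C\tn f_s\tn g_s,\qquad\tn{fg}_{s+1}\le C\bigl(\tn f_s\tn g_{s+1}+\tn f_{s+1}\tn g_s\bigr),$$
and the same bounds hold for each term of the Leibniz expansions. If $F$ is smooth and $\tn f_s\le\Xi$, then $\tn{F(x,f)}_s\le C_\Xi$ and $\tn{F(x,f)}_{s+1}\le C_\Xi(1+\tn f_{s+1})$.
\end{lem}

\begin{proof}
The first bound follows from \eqref{sob} applied to $Z^if\,Z^{k-i}g$ in $H^{s-k}$. The bound for $F(x,f)$ at order $s$ follows in the same way from the chain rule and the embedding $H^2\subset L^\infty$. For the bounds at order $s+1$, apply these estimates to the first derivatives of $fg$ and of $F(x,f)$.
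\end{proof}

\begin{prop}\label{data}
Let $U_0\in\cD^m(q_0)$. Then
\begin{equation}\label{norm}
\|U_0\|_m^2\le C\Bigl(\|Y_0\|_m^2+\sum_j\sigma_j^{2m+1}I_j\Bigr),
\end{equation}
with $C$ locally uniform in $q_0$. Moreover, for small $\eps$ there are compatible data $(q_0,U_0^\eps)$ such that $\|U_0^\eps-U_0\|_m=O(\eps)$.
\end{prop}

\begin{proof}
If $W$ is a finite sum of modes, each $\cL_{q_0}^kW$ satisfies the boundary condition and has a curl-free velocity. Iterating \eqref{ell} gives $\|W\|_m\le C\sum_{k\le m}\|\cL_{q_0}^kW\|$. By \eqref{rot}, the series \eqref{dec} for $U_0$ converges in $H^m$, and \eqref{norm} holds. In particular $\cL_{q_0}^kU_0$ satisfies the boundary condition for $k\le m-1$.

We work in the chart centered at $q_0$, and set $\mathsf BU=v\cdot n-K\cdot\theta$. By \eqref{fast} and \eqref{sob}, the map
$$\mathsf C(\eps,U)=\bigl(\mathsf B\,\mathcal U_k(\eps,q_0,U)\bigr)_{k\le m-1}\in\prod_{k\le m-1}H^{m-k-1/2}(\partial\cF_{q_0})$$
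is of class $C^1$ near $(0,U_0)$ in $\R\times H^m$. At $\eps=0$ it is the linear map $U\mapsto(\mathsf B(-\cL_{q_0})^kU)_k$, which vanishes at $U_0$.

This linear map has a bounded right inverse. Indeed, take $U=(p,\nabla f,0)$ with $p\in H^m$ and $f\in H^{m+1}$. Assume that the traces of $\Delta^ip$ for $2i\le m-1$, and of $\Delta^if$ for $2i\le m$, are zero. Then all the solid components vanish, and
$$\mathsf B\cL_{q_0}^{2i}U=\partial_n\Delta^if,\qquad\mathsf B\cL_{q_0}^{2i+1}U=\partial_n\Delta^ip .$$
The boundary operators $1,\partial_n,\Delta,\partial_n\Delta,\dots$ are triangular with respect to the normal derivatives. By the trace theorem, their values can be prescribed arbitrarily, with a bounded linear lifting. The implicit function theorem now gives $U_0^\eps=U_0+O(\eps)$ with $\mathsf C(\eps,U_0^\eps)=0$.
\end{proof}

\end{document}
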